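\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\let\Re=\undefined
\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{{\mathcal S_2}}

\begin{document}
\title[Rough long-range potentials and generic mass tensor]
{The absolutely continuous spectrum of planar Schr\"odinger operators with rough long-range potential and generic mass tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the operator $-\dv A\nabla+V$ in the plane, assuming only that $V$ is real and $|V(x)|\le C(1+|x|)^{-1+\eps}$ with a small absolute constant $\eps>0$. We prove that, for every such $V$ and almost every constant positive matrix $A$, the absolutely continuous spectrum fills $[0,\infty)$ with infinite multiplicity and the singular spectrum has Hausdorff dimension less than one. In other words, the conclusion of Simon's conjecture holds for $-\Delta+V(Sx)$ for almost every linear map $S$.
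\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a real positive definite $2\times2$ matrix (the inverse mass tensor) and let $p(\xi)=A\xi\cdot\xi$. Consider the operator
\begin{equation}\label{H}
H=H_0+V,\qquad H_0=-\dv A\nabla=p(D),\quad D=-i\nabla,
\end{equation}
in $L^2(\R^2)$, where $V$ is a real measurable function and
\begin{equation}\label{decay}
|V(x)|\le C_0\langle x\rangle^{-\gamma},\qquad \langle x\rangle=(1+|x|^2)^{1/2}.
\end{equation}
If $\gamma>1$, the absolutely continuous (a.c.) part of $H$ is unitarily equivalent to $-\Delta$ by the short-range theory \cite{Ag}. Does the a.c. spectrum survive for some $\gamma<1$, if nothing but \eqref{decay} is known about $V$?

On the line it survives for $\gamma>1/2$ \cite{CK,Re1} and even for all $V\in L^2$ \cite{DK}. Simon \cite{Si} conjectured that in $\R^d$ the condition $\int V^2\langle x\rangle^{1-d}dx<\infty$ gives a.c. spectrum of infinite multiplicity on $[0,\infty)$. The known theorems that reach $\gamma<1$ in dimension $d\ge2$ need some structure of $V$, such as oscillation \cite{D04,LNS}, regularity in the angular variable \cite{Pe,Sa}, or randomness \cite{Bo}. The survey \cite{Dsur} points out that under \eqref{decay} alone the problem is open however close $\gamma$ is to $1$. Recently Becker and Yang \cite{BY} disproved Simon's conjecture by constructing potentials, made of lenses and thin barriers, with pure point spectrum. It is therefore natural to ask in what form the conjecture can be saved.

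Denisov \cite{Dgen,D13,Dwp} proposed to keep the rough potential fixed and to take a generic coefficient in the differential operator. He studied evolution equations that model \eqref{H}. In \cite{D13} he obtained localization on the Fourier side and WKB asymptotics for such a model when the symbol is nondegenerate and $\gamma<1$ is close to $1$. Here we show that this point of view leads to a spectral theorem for \eqref{H} itself. There is an absolute $\gamma<1$ such that, for every $V$ satisfying \eqref{decay} and almost every $A$, the a.c. part of $H$ is unitarily equivalent to $-\Delta$. To our knowledge, this is the first theorem on the a.c. spectrum in $\R^d$, $d\geq 2$, that passes the short-range threshold by a power and assumes only a bound on $|V|$. The power we gain is very small, and the theorem says nothing about any prescribed $A$.

We have to show that a wave sent from the origin does not return from a large distance $R$. On this scale the potential has strength $R^{1-\gamma}\gg1$, so the Born series is of no use. We prove that, for most $A$, the only parts of $V$ that can turn a wave by a noticeable angle are a few plane waves $e^{iG\cdot x}$. Each of them couples points $\xi$ and $\xi+G$ of the ellipse $p=E$, and for most $E$ no distant third point gets involved. The group velocities at these two points have the same positive component in the direction $A$-orthogonal to $G$. So the wave may be reflected many times, but it keeps drifting in that direction.

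Several ideas are borrowed. The comparison with a transport equation in Lemma~\ref{wkb} is a stationary analog of the one in \cite[Section 4]{D13}. A potential is split into parts of different complexity in \cite{Dwp}, and our splitting follows the use of large Fourier coefficients in additive combinatorics (see, e.g., \cite{Go}). Two-point Bragg resonances are familiar from the theory of periodic operators \cite{FKT}. Norms weighted by the square root of the symbol were combined with averaging over parameters in \cite{HT}.

The second section contains the main theorem and reduces it to an estimate for the derivative of the resolvent. In the third section we show that the solution leaves a disc of radius slightly less than $R$. The potential is decomposed in the fourth section, which is the only place where $A$ has to vary. The fifth section gives localization on the Fourier side, and the sixth completes the proof. Two elementary lemmas are placed in the Appendix.

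We write $\|\cdot\|$ for the norm in $L^2(\R^2)$ and for the operator norm, $\|\cdot\|_q$ for the $L^q$ norm, and $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm. The inner product is linear in the first argument. The disc with center $\xi$ and radius $\rho$ is $B(\xi,\rho)$, and $\one_\Sigma$ is the indicator of a set $\Sigma$. We fix a smooth radial function $\vartheta$ with $\one_{B(0,1)}\le\vartheta\le\one_{B(0,2)}$.

\section{The spectrum for generic $A$}

\begin{theorem}\label{main}
There is an absolute constant $\eps>0$ with the following property. Let $V$ be real and satisfy \eqref{decay} with $\gamma=1-\eps$. Then, for Lebesgue almost every positive definite $A$,
\begin{itemize}
\item[(a)] the a.c. part of $H$ is unitarily equivalent to $-\Delta$, i.e., it has spectrum $[0,\infty)$ and infinite multiplicity at a.e. positive energy;
\item[(b)] the singular part of $H$ is carried by a set of Hausdorff dimension at most $1-\eps/4$.
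\end{itemize}
\end{theorem}

The substitution $y=Sx$ turns $-\Delta+V(Sx)$ into \eqref{H} with $A=SS^T$. Hence (a) and (b) hold for $-\Delta+V(Sx)$ for a.e. $S\in GL(2,\R)$.
\smallskip

{\bf Open problem.} Find the optimal range of $\gamma$ in (a). Is there an analog in $\R^3$?
\smallskip

Fix a compact interval $J\subset(0,\infty)$ and a compactly supported $f\in L^2$. Put
\[
\Omega=\{(A,E):\|A-I\|\le1/100,\ E\in J\},\qquad m(z)=\langle(H-z)^{-1}f,f\rangle .
\]
Integrals over $\Omega$ are taken in the Lebesgue measure $dA\,dE$. Implicit constants may depend on $\eps,C_0,J,f$, but not otherwise on $V$. For any self-adjoint operator,
\begin{equation}\label{trivial}
|m'(E+i/R)|\le R\Im m(E+i/R),\qquad \int_\R\Im m(E+i/R)\,dE=\pi\|f\|^2 .
\end{equation}
Our main estimate improves this by a power of $R$.

\begin{theorem}\label{deriv}
If $\eps>0$ is a sufficiently small absolute constant and $V$ is as in Theorem~\ref{main}, then
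\[
\int_\Omega\bigl|R^{-1}m'(E+i/R)\bigr|^{1/2}\lesssim R^{-\eps/2},\qquad R\ge1 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Linear changes of variables preserve \eqref{decay} up to the value of $C_0$. By a countable covering, it is enough to consider $\|A-I\|\le1/100$ and a fixed $J$. The spectrum in $(-\infty,0]$ is at most countable, since $V$ tends to zero. For $n\geq1$ let
\[
d_n(A,E)=\sup\{2^{-n}|m'(z)|:\ |\Re z-E|\le2^{-n},\ 2^{-n-1}\le\Im z\le2^{-n}\}.
\]
The function $|m'|^{1/2}$ is subharmonic. The mean value inequality and Theorem~\ref{deriv}, applied to a slightly larger interval, give
\begin{equation}\label{dn}
\int_\Omega d_n^{1/2}\lesssim2^{-n\eps/2},\qquad\text{hence}\qquad
\int_\Omega|m(E+i0)-m(E+i2^{-n})|^{1/2}\lesssim2^{-n\eps/2}.
\end{equation}

(a) Let $H^{(s)}=H_0+V\one_{\{|x|>s\}}$, and let $m^{(s)}$ and $m_0$ correspond to $H^{(s)}$ and $H_0$. The bounds \eqref{dn} hold for all these functions with the same constant. For fixed $n$, $m^{(s)}(E+i2^{-n})\to m_0(E+i2^{-n})$ uniformly as $s\to\infty$. Therefore
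\begin{equation}\label{measure}
m^{(s)}(E+i0)\to m_0(E+i0)\quad\text{in measure on }\Omega .
\end{equation}
Take $f_0\in C_c^\infty$ whose Fourier transform has no zeros on the ellipses $p=E$, $(A,E)\in\Omega$. Let $f_j=D_1^jf_0$, $1\le j\le l$, and consider the matrix of a.c. densities of the spectral measures of the pairs $f_i,f_j$. For $H_0$ it is the Gram matrix of the functions $\xi_1^j\widehat f_0$ on the ellipse, so it is positive definite. By polarization and \eqref{measure}, the matrices for $H^{(s)}$ converge to it a.e. on $\Omega$ along a sequence $s\to\infty$. Thus, for a.e. $A$ and a.e. $E\in J$, some $H^{(s)}$ from this sequence has a.c. multiplicity at least $l$ at $E$.

The difference of the resolvents of $H$ and $H^{(s)}$ is a product of two Hilbert--Schmidt operators, so it is trace class. By the Birman--Kuroda theorem \cite[Theorem XI.9]{RS}, their a.c. parts are unitarily equivalent. Since $l$ is arbitrary, (a) follows.

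(b) By \eqref{dn}, for a.e. $A$ we have $\int_Jd_n^{1/2}dE=O(2^{-n\eps/3})$. For such $A$, there are only $O(2^{n(1-\eps/4)})$ dyadic intervals $I\subset J$ of length $2^{-n}$ for which $2^{-n}|m'|>2^{-n\eps/6}$ somewhere in $I\times[2^{-n-1},2^{-n}]$. The points that lie in infinitely many of them form a set of dimension at most $1-\eps/4$. At every other interior point of $J$, $m(E+iy)$ stays bounded as $y\downarrow0$, so these points carry no singular spectral measure of $f$. It remains to let $f$ run through a countable dense set.
\end{proof}

The rest of the paper is the proof of Theorem~\ref{deriv}. By \eqref{trivial} we can assume that $R$ is large. We use the notation
\[
z=E+i/R,\qquad X=R^\eps,\qquad \Lambda=(R|H_0-z|)^{-1/2}.
\]
Notice that $\|\Lambda\|\le1$. Several statements below contain a parameter $K$. It is always assumed that $X\le K\le R^c$, where $c>0$ is a small absolute constant, specific to each statement. In particular, $\log R\lesssim K$. Exponents denoted by $C$ are absolute and do not depend on $\eps$. We will only use values $K=X^C$, so $\eps$ can be fixed at the very end.

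\section{The escape from a smaller disc}

Let
\[
u_+=(H-z)^{-1}f,\qquad u_-=(H-\bar z)^{-1}f,\qquad r=RX^{-24}.
\]
Then $m'(z)=\langle u_+,u_-\rangle$.

\begin{lemma}\label{escape}
Suppose, in addition, that $V=0$ for $|x|>XR$. For each $A$ and all $E\in J$ outside a set of measure $O(1/X)$,
\begin{equation}\label{apriori}
\|u_\pm\|_{H^2}^2\lesssim XR,\qquad \int_{|x|<r}|\nabla u_\pm|^2dx\lesssim X^{-5}R .
\end{equation}
\end{lemma}

\begin{proof}
After a linear change of variables we can take $A=I$, provided we estimate the integral over $|x|<2r$. Let $h=X^6/R$ and $P_E=\one_{[E-h,E+h]}(H)$. By the spectral theorem,
\[
\int_\R\|u_\pm\|^2dE\lesssim R,\qquad\int_\R\|(1-P_E)u_\pm\|^2dE\lesssim1/h .
\]
Chebyshev's inequality and the equation give the first bound in \eqref{apriori}, and also $\|(1-P_E)u_\pm\|_{H^2}^2\lesssim X^{-5}R$.

To handle $P_Eu_\pm$ we use a Morawetz multiplier. Let $a=r(r^2+|x|^2)^{1/2}$ and $b=\nabla a$. Then $|b|\le\min(|x|,r)$, $|\dv b|\lesssim1$ and $|\Delta^2a|\lesssim r^{-2}$. The Hessian $a''$ is nonnegative, and $a''\gtrsim I$ for $|x|<2r$. Define $Q=b\cdot\nabla V=\dv(bV)-V\dv b$ as a form on $H^1$. Integration by parts gives
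\[
\Re\bigl\langle(H-E)w,\ b\cdot\nabla w+\tfrac12(\dv b)w\bigr\rangle
=\int\Bigl(a''\nabla w\cdot\nabla\bar w-\tfrac14(\Delta^2a)|w|^2\Bigr)dx-\tfrac12\langle Qw,w\rangle .
\]
For $w=P_Ew$ we obtain
\begin{equation}\label{mor}
\int_{|x|<2r}|\nabla w|^2dx\lesssim\bigl(hr+r^{-2}+\|P_EQP_E\|\bigr)\|w\|^2 .
\end{equation}
We claim that
\begin{equation}\label{hs}
\int_J\|P_EQP_E\|_\HS^2\,dE\lesssim hrX^5=X^{-13}.
\end{equation}
Given this, $\|P_EQP_E\|\le X^{-6}$ outside a set of measure $O(1/X)$, and \eqref{mor} with $w=P_Eu_\pm$ finishes the proof.

Let $V_j$ be the restriction of $V$ to $2^j\le\langle x\rangle<2^{j+1}$, and put
\[
Q_j=b\cdot\nabla V_j,\qquad \delta=2^{-j(1-\eps)}+h,\qquad \widetilde P_t=\one_{[t-2\delta,t+2\delta]}(H).
\]
We have $P_E\le\widetilde P_t$ for $|E-t|\le\delta$, and $\int P_E\,dE=2h$. So the integral of $\|P_EQ_jP_E\|_\HS^2$ over $|E-t|\le\delta$ is at most $2h\|\widetilde P_tQ_j\widetilde P_t\|_\HS^2$. Integration in $t$ gives
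\[
\int_J\|P_EQ_jP_E\|_\HS^2\,dE\lesssim\frac h\delta\int_J\|\widetilde P_tQ_j\widetilde P_t\|_\HS^2\,dt .
\]
Let $\chi_j$ be a cutoff, smooth on the scale $2^j$, equal to $1$ near $\supp V_j$ and supported where $\langle x\rangle\sim2^j$. Since $|V|\lesssim\delta$ there, $\|(H_0-t-i\delta)\chi_j\widetilde P_t\|\lesssim\delta$. Hence
\[
\|\widetilde P_tQ_j\widetilde P_t\|_\HS^2\lesssim\delta^4\int|\widehat Q_j(\zeta)|^2\Theta(t,\zeta)\,d\zeta,\qquad
\Theta=\int\frac{d\xi}{|p(\xi)-t-i\delta|^2\,|p(\xi+\zeta)-t-i\delta|^2}.
\]
Next,
\[
\int_J\Theta(t,\zeta)\,dt\lesssim\delta^{-2}|\zeta|^{-1}\langle\zeta\rangle^{-3}.
\]
Indeed, for large $\zeta$ one of the two factors of the integrand is $O(|\zeta|^{-4})$ and the other has integral $O(1/\delta)$ in $\xi$. For bounded $\zeta$, large $\xi$ contribute $O(1)$. For bounded $\zeta$ and $\xi$, the integral in $t$ is at most $C\delta^{-1}\bigl((p(\xi+\zeta)-p(\xi))^2+\delta^2\bigr)^{-1}$, and $p(\xi+\zeta)-p(\xi)$ is an affine function of $\xi$ with gradient $2\zeta$.

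Using $L^{4/3}\subset\dot H^{-1/2}$ and $2^j\lesssim XR\le r^2$, we conclude that
\[
\int_J\|P_EQ_jP_E\|_\HS^2\,dE\lesssim h\delta\bigl(\|bV_j\|^2+\|V_j\|_{4/3}^2\bigr)
\lesssim h\delta\,2^{2j\eps}\min(2^j,r)^2\lesssim hrX^4 .
\]
There are $O(\log R)$ values of $j$, so \eqref{hs} follows.
\end{proof}

\section{The decomposition of the potential for generic $A$}

The next theorem says that, near the ellipse $p=E$, multiplication by a bounded function is close to multiplication by a short sum of slowly modulated plane waves.

\begin{theorem}\label{decomp}
Let $\|g\|_\infty\le K$, $\|g\|\le KR$, and $\widehat g(\zeta)=0$ for $|\zeta|<1/K$. There is a decomposition
\[
g=g^\flat+\sum_{G\in\mathcal G}g_G,
\]
independent of $A$ and $E$, such that
\[
\#\mathcal G\le K^C,\qquad|G|\ge1/(2K),\qquad\supp\widehat g_G\subset B(G,K^C/R),\qquad\|g_G\|_\infty\lesssim K,
\]
and $\|\Lambda g^\flat\Lambda\|\lesssim1/K$ outside a subset of $\Omega$ of measure $O(1/K)$.
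\end{theorem}

Let $N=K^{C_*}$, where the absolute constant $C_*$ is large compared to the exponents $C$ in the two proofs below. Those exponents do not depend on $C_*$. Put
\[
\rho=N^7/R,\qquad\delta=N^6/R,\qquad L(e)=(1+R^2e^2)^{-1/2}\one_{[-\delta,\delta]}(e),
\]
so that $\|L\|_1\lesssim K/R$. For a function $h$ define
\[
T(h)=L(H_0-E)^{1/2}\,h\,L(H_0-E)^{1/2}.
\]
By a sector we mean a set $\{1/K\le|\zeta|\le C_J,\ |\arg\zeta-\alpha|\le1/20\}$, where $C_J$ is a large constant depending on $J$. Kernels of operators are taken on the Fourier side.

\begin{lemma}\label{offdiag}
Let $\widehat h_1,\widehat h_2$ be supported in one sector, and let $k$ be the kernel of $T(h_1)^*T(h_2)$. Then
\[
\int_\Omega\iint_{|\eta-\eta'|>\rho}|k(\eta,\eta')|^2\,d\eta\,d\eta'\lesssim\frac{K^C}{R^4\rho}\,\|h_1\|_{8/3}^2\|h_2\|_{8/3}^2 .
\]
\end{lemma}

\begin{proof}
Rotations preserve $\Omega$ and its measure, so we can take $\alpha=\pi/4$. Write $\eta'=\eta+w$, $e=p(\eta)-E$, $e'=p(\eta')-E$, and $\zeta'=\zeta-w$. Up to a constant factor,
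\[
k(\eta,\eta')=\sqrt{L(e)L(e')}\int F_w(\zeta)L(\Psi)\,d\zeta,\qquad
F_w(\zeta)=\overline{\widehat h_1(\zeta)}\,\widehat h_2(\zeta'),\quad\Psi=p(\eta+\zeta)-E .
\]
The vector $A(2\eta+w)$ has scalar product $e'-e$ with $w$. Let $\tau$ be its component along $w^\perp/|w|$, where $w^\perp=(-w_2,w_1)$. For fixed $A$ and $w$ we pass from $(E,\eta)$ to $(e,e',\tau)$. Then $dE\,d\eta\sim|w|^{-1}de\,de'\,d\tau$, $|\tau|\lesssim1$, and
\[
\Psi=A\zeta\cdot\zeta'+\tau Z(\zeta)+l(\zeta),\qquad
Z=\frac{\zeta\cdot w^\perp}{|w|},\qquad l=e+(e'-e)\frac{\zeta\cdot w}{|w|^2}.
\]
The affine function $l$ has coefficients $O(\delta/\rho)=O(1/N)$. Now fix $w,e,e',A_{11},A_{12}$ and let $\lambda=A_{22}$ and $\tau$ vary. We will show that
\begin{equation}\label{smoothing}
\Bigl\|\int F_w(\zeta)L(\Psi)\,d\zeta\Bigr\|_{L^2(d\lambda\,d\tau)}\lesssim K^C\|L\|_1\|F_w\|_{H^{-1/2}} .
\end{equation}

On the support of $F_w$ both $\zeta$ and $\zeta'$ lie in the sector, so $A\zeta\cdot\zeta'\gtrsim K^{-2}$. Thus $L(\Psi)\ne0$ forces $|Z|\gtrsim K^{-2}$. We can therefore insert in the integral a cutoff $\chi(\zeta)$, independent of $\lambda,\tau$, with $|\nabla\chi|\lesssim K^2$ and such that near its support
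\[
K^{-1}\lesssim\zeta_2,\zeta_2'\lesssim1,\qquad t=\zeta_1/\zeta_2\in[\tfrac12,2],\qquad t'=\zeta_1'/\zeta_2'\in[\tfrac12,2],\qquad|Z|\gtrsim K^{-2}.
\]
Take a test function $\varphi(\lambda,\tau)$ supported in the range of $(\lambda,\tau)$, and let $\mathcal R\varphi$ be its Radon transform from Lemma~\ref{radon}. The substitution $e''=\Psi$ for $\lambda$ gives
\begin{equation}\label{dual}
\iint\varphi\,L(\Psi)\,d\lambda\,d\tau=\int L(e'')\,\frac{\mathcal R\varphi(\Phi(\zeta))}{\zeta_2\zeta_2'}\,de'',\qquad
\Phi=\Bigl(A_{11}tt'+A_{12}(t+t')+\frac{l-e''}{\zeta_2\zeta_2'},\ \frac{Z}{\zeta_2\zeta_2'}\Bigr).
\end{equation}
The second component of $\Phi$ equals $(t-t')/|w|$, and the map $\zeta\mapsto(t,t')$ has Jacobian $(t-t')/(\zeta_2\zeta_2')$. Hence
\[
|\det\Phi'|=\bigl(A_{11}(t+t')+2A_{12}\bigr)\frac{|Z|}{(\zeta_2\zeta_2')^2}+O(K^C/N)\gtrsim K^{-2}.
\]
Also $\|\Phi\|_{C^2}\lesssim K^C$, so $\supp\chi$ is covered by $O(K^C)$ discs on which $\Phi$ is injective. It follows that the operator $\Gamma\mapsto\chi(\zeta_2\zeta_2')^{-1}\,\Gamma\circ\Phi$ has norm $O(K^C)$ in $L^2$ and in $H^1$, and by interpolation in $H^{1/2}$. It also maps $W^{1,\infty}$ to $H^1$ with norm $O(K^C)$. By Lemma~\ref{radon}, the product of $\chi$ and \eqref{dual} has $H^{1/2}$ norm $O(K^C\|L\|_1\|\varphi\|)$. This is the dual form of \eqref{smoothing}.

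Square \eqref{smoothing} and integrate in the remaining variables. The quantity in the lemma is at most a constant times $K^CR^{-4}\rho^{-1}\int\|F_w\|_{H^{-1/2}}^2dw$. Finally, by Plancherel's theorem and the Hardy--Littlewood--Sobolev inequality,
\[
\int\|F_w\|_{H^{-1/2}}^2\,dw=c\iint\frac{|h_1(x)|^2|h_2(x')|^2}{\langle x-x'\rangle}\,dx\,dx'\lesssim\|h_1\|_{8/3}^2\|h_2\|_{8/3}^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{decomp}]
Take $0\le\vartheta_1\in C_c^\infty$ whose integer translates sum to $1$. Put $g_G=\vartheta_1((D-G)/\rho)g$ for $G\in\rho\mathbb Z^2$, and let $\mathcal G=\{G:\|g_G\|>R/N\}$. Then $\#\mathcal G\lesssim K^2N^2$, and the stated properties of $g_G$ are clear. The remainder satisfies
\begin{equation}\label{light}
\|g^\flat\|\le KR,\qquad\|g^\flat\|_\infty\lesssim K^3N^2,\qquad\sup_\zeta\int_{B(\zeta,\rho)}|\widehat{g^\flat}|^2\lesssim R^2N^{-2}.
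\end{equation}
Since $\|\Lambda-L(H_0-E)^{1/2}\|\le N^{-3}$, we have $\|\Lambda g^\flat\Lambda-T(g^\flat)\|\lesssim K^3/N$. Only bounded frequencies of $g^\flat$ enter $T(g^\flat)$. A smooth partition therefore represents it as a sum of $O(1)$ operators $T=T(h)$, where $\widehat h$ is supported in a sector, $|\widehat h|\le|\widehat{g^\flat}|$, and $\|h\|_\infty\lesssim K^CN^2$. By Chebyshev's inequality it suffices to prove
\begin{equation}\label{S4}
\int_\Omega\|T^*T\|_\HS^2\lesssim K^CN^{-2}.
\end{equation}

Let $k$ be the kernel of $T^*T$. Since $\|h\|_{8/3}^4\le\|h\|^3\|h\|_\infty\lesssim K^CN^2R^3$, Lemma~\ref{offdiag} shows that the region $|\eta-\eta'|>\rho$ contributes $O(K^CN^{-5})$ to \eqref{S4}. Choose an even function $\kappa\ge0$ with $\int\kappa\lesssim1$, $\widehat\kappa\ge\one_{B(0,\rho)}$ and $\supp\widehat\kappa\subset B(0,C\rho)$. With $T_y=T(h(\cdot-y))$, the integral of $|k|^2$ over the remaining region is at most
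\[
\iint\widehat\kappa(\eta-\eta')|k(\eta,\eta')|^2d\eta\,d\eta'=\int\kappa(y)\tr(T_y^*T_yT^*T)\,dy=\int\kappa(y)\|T_yT^*\|_\HS^2\,dy .
\]
As $T(h)^*=T(\bar h)$, Lemma~\ref{offdiag} applies to the kernel of $T_yT^*$ as well. Its part with $|\xi-\xi'|>\rho$ again contributes $O(K^CN^{-5})$. In what is left we integrate in $y$ and get
\[
\int_{|\xi-\xi'|\le\rho}\widehat\kappa(\eta-\eta')\,T(\xi,\eta)\overline{T(\xi',\eta)}\,T(\xi',\eta')\overline{T(\xi,\eta')}\,d\xi\,d\xi'\,d\eta\,d\eta' .
\]
Group the first factor $T$ with the third and the second with the fourth. By the Cauchy--Schwarz inequality, the integral is bounded by a constant times
\begin{equation}\label{diag}
\iint_{|\zeta-\zeta'|\lesssim\rho}|\widehat h(\zeta)|^2|\widehat h(\zeta')|^2\omega(\zeta)\omega(\zeta')\,d\zeta\,d\zeta',\qquad
\omega(\zeta)=\int L(p(\eta)-E)L(p(\eta+\zeta)-E)\,d\eta .
\end{equation}
Let $(s,y)$ be the coordinates of $\eta+\zeta/2$ in an $A$-orthonormal basis whose first vector is parallel to $\zeta$. The two arguments of $L$ are $y^2+c_\pm(s)-E$, where $|c_+-c_-|\sim|s||\zeta|$. For $L_0(e)=(1+R|e|)^{-1}\gtrsim L(e)$ we have
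\[
L_0(e)L_0(e')\lesssim L_0(e-e')\bigl(L_0(e)+L_0(e')\bigr),\qquad
\int_{|y|\lesssim1}L_0(y^2-a)\,dy\lesssim\frac{\log R}{R\,(|a|+1/R)^{1/2}} .
\]
Minkowski's inequality for the integral over $|s|\lesssim1$ now gives $\|\omega(\zeta)\|_{L^2(J,dE)}\lesssim KR^{-2}\log^3R$. By \eqref{light}, the integral of \eqref{diag} over $\Omega$ is $O(K^CN^{-2})$. This proves \eqref{S4}.
\end{proof}

\section{The localization on the Fourier side}

For $G\ne0$ let $J_G=\{E\in J:E>p(G)/4\}$. If $E\in J_G$, the equations $p(\xi)=p(\xi+G)=E$ have two solutions
\begin{equation}\label{chord}
\xi_G^\pm=-G/2\pm tn,\qquad t=\sqrt{E-p(G)/4},\quad An\cdot G=0,\quad p(n)=1 .
\end{equation}
We call the two-point sets $\{\xi_G^\pm,\xi_G^\pm+G\}$ the \emph{chords} of $G$, and their elements the endpoints. The vectors $G$ and $-G$ have the same chords. We will show that a wide wave packet with frequencies on a chord stays on that chord.

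\begin{theorem}\label{local}
Let $U$ be real, $\|U\|_\infty\le K/R$, $\|U\|\le K$, and let $|G|\ge1/K$. The following holds outside a subset of $\Omega$ of measure $O(1/K)$. If $Z$ is a chord of $G$ and $\widehat F$ is supported within distance $K/R$ of $Z$, then $\psi=(H_0+U-E\pm i/R)^{-1}F$ satisfies
\[
\bigl\|\one_{\{\dist(\cdot,Z)>R^{-1/3}\}}(D)\psi\bigr\|\lesssim K^{-1}R\|F\| .
\]
\end{theorem}

We start with the case when the frequencies of $U$ are too low to connect the endpoints.

\begin{lemma}\label{wkb}
Let $U$ and $G$ be as above, and suppose that $\widehat U(\zeta)=0$ for $|\zeta|>|G|/2$. The following holds for each $A$ and all $E\in J_G$ outside a set of measure $O(1/K)$. If $\xi$ is an endpoint of a chord of $G$ and $\supp\widehat F\subset B(\xi,K/R)$, then
\[
\bigl\|\one_{\{|\cdot-\xi|>R^{-1/2}\}}(D)(H_0+U-E\pm i/R)^{-1}F\bigr\|\lesssim K^CR^{5/6}\|F\| .
\]
\end{lemma}

\begin{proof}
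Let $\|F\|=1$, so that $\|F\|_\infty\lesssim K/R$. Put $\sigma=R^{-2/3}$, $M=\vartheta(D/\sigma)U$ and $\mathbf v=2A\xi$. Define the amplitude $a$ and the corrector $q$ by
\[
(\mathbf v\cdot D+M\pm i/R)a=e^{-i\xi\cdot x}F,\qquad(p(\xi+D)-E\pm i/R)q=M-U .
\]
Since $M$ is real, integration along lines shows that the inverse of the transport operator has norm at most $R$ both in $L^2$ and in $L^\infty$. Differentiating the equation, we get
\[
\|\partial^\alpha a\|\lesssim K^CR\sigma^{|\alpha|},\qquad\|\partial^\alpha a\|_\infty\lesssim K^C\sigma^{|\alpha|}\quad(|\alpha|\le2),\qquad\|\mathbf v\cdot Da\|_\infty\lesssim K^C/R .
\]
The function $q$ does not depend on $F$. The frequencies of $M-U$ lie in $\sigma\le|\zeta|\le|G|/2$, so Lemma~\ref{geom}(ii) gives
\[
\int_{J_G}\|q\|^2dE\lesssim K^3R/\sigma,\qquad\int_{J_G}\|\nabla q\|^2dE\lesssim K^3R .
\]
Thus $\|q\|\le K^2R^{5/6}$ and $\|\nabla q\|\le K^2R^{1/2}$ outside a set of measure $O(1/K)$. A direct calculation shows that
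\[
(H_0+U-E\pm i/R)\bigl(e^{i\xi\cdot x}a(1+q)\bigr)
=F+e^{i\xi\cdot x}\bigl[(1+q)\,p(D)a+q\,(\mathbf v\cdot D+U)a+2ADa\cdot Dq\bigr].
\]
The expression in square brackets has norm $O(K^CR^{-1/6})$, and $\|aq\|\lesssim K^CR^{5/6}$. So the exact solution differs from $e^{i\xi\cdot x}a$ by $O(K^CR^{5/6})$ in $L^2$. The part of $a$ with frequencies larger than $R^{-1/2}$ has norm at most $R^{1/2}\|\nabla a\|\lesssim K^CR^{5/6}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\|F\|=1$, $U^0=\vartheta(10KD)U$ and $U^1=U-U^0$. Apply Theorem~\ref{decomp} to $RU^1$ with $K^5$ in place of $K$, and discard the exceptional set. We get $U^1=U^\flat+U^\sharp$ with
\begin{equation}\label{flat}
\|\Lambda U^\flat\Lambda\|\lesssim K^{-5}/R .
\end{equation}
Add $G$ to the resulting set $\mathcal G$, and then add the negatives of all its elements. For a suitable $Y=K^C\ge K^5$, we have $\#\mathcal G\le Y$, $|G'|\ge1/Y$ for $G'\in\mathcal G$, $\|U^\sharp\|_\infty\le Y/R$, and $\widehat{U^\sharp}$ is supported within $Y/R$ of $\mathcal G$. After discarding another set of measure $O(1/Y)$ we can assume that
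\begin{itemize}
\item[(1)] $|E-p(G')/4|\ge Y^{-2}$ for all $G'\in\mathcal G$;
\item[(2)] $|p(\xi_{G'}^\pm+G'')-E|\ge Y^{-4}|G''-G'|$ whenever $G',G''\in\mathcal G$ both have chords;
\item[(3)] the conclusion of Lemma~\ref{wkb}, with $Y^7$ in place of $K$, holds for $U^0$ and all $G'\in\mathcal G$ with $|G'|\ge1/(2K)$.
\end{itemize}
For (2) we used Lemma~\ref{geom}(ii) with $\tau=Y^{-3}$ for each of at most $Y^2$ pairs.

Consider the chords of all vectors in $\mathcal G$. Call two of them adjacent if they have endpoints $\xi',\xi''$ with $|\xi'-\xi''|\le2R^{-1/2}$. If their other endpoints are $\xi'+G'$ and $\xi''+G''$, then $|p(\xi'+G'')-E|\lesssim R^{-1/2}$, and (2) gives $|G'-G''|\lesssim Y^4R^{-1/2}$. So adjacent chords are close at both ends. Let $\mathcal C$ be the connected component of $Z$. It has at most $2Y$ elements. Hence every chord in $\mathcal C$ is $O(Y^5R^{-1/2})$-close to $Z$ at both ends and has length at least $1/(2K)$.

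Let $P$ and $\widetilde P$ be the Fourier projections onto the unions of discs of radii $Y^7/R$ and $R^{-1/2}$, respectively, centered at the endpoints of the chords in $\mathcal C$. Then $PF=F$, and the frequencies in the range of $\widetilde P$ are within $R^{-1/3}$ of $Z$. We compare $\psi$ with
\[
\widetilde\psi=(H_0+U^0+PU^1P-E\pm i/R)^{-1}F .
\]
The perturbation of $H_0$ here is self-adjoint and has norm $O(K/R)$. Therefore
\begin{equation}\label{model}
\|\widetilde\psi\|\le R,\qquad\|\Lambda^{-1}\widetilde\psi\|\le\|\Lambda^{-2}\widetilde\psi\|\lesssim KR .
\end{equation}
Moreover, $(H_0+U^0-E\pm i/R)\widetilde\psi=F-PU^1P\widetilde\psi$. The right-hand side lies in the range of $P$ and has norm $O(K)$. Split it into $O(Y)$ pieces, one for each disc, and use (3). This gives
\begin{equation}\label{tail}
\|(1-\widetilde P)\widetilde\psi\|\lesssim Y^CR^{5/6}\le Y^{-2}R .
\end{equation}
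It remains to estimate $\psi-\widetilde\psi$. By the resolvent identity, $\|(H_0+U-E\pm i/R)^{-1}w\|\lesssim KR\|\Lambda w\|$. Hence
\begin{equation}\label{compare}
\|\psi-\widetilde\psi\|\lesssim KR\,\|\Lambda(U^1-PU^1P)\widetilde\psi\| .
\end{equation}
By \eqref{flat} and \eqref{model}, the part $U^\flat$ contributes $O(K^{-4})$ to the last norm.

For the other part, put $T=U^\sharp-PU^\sharp P$ and let $P_0$ be the Fourier projection onto $\Sigma=\{|p-E|\le Y^4/R\}$. We claim that $P_0TP_0\widetilde P=0$. Indeed, let $\eta,\eta'\in\Sigma$ and $\eta'-\eta\in\supp\widehat{U^\sharp}$. By (1) and Lemma~\ref{geom}(i), these points are within $O(Y^6/R)$ of the two endpoints of some chord. If $\eta$ belongs to one of the discs defining $\widetilde P$, this chord is in $\mathcal C$. Then the symbol of $P$ equals $1$ at both $\eta$ and $\eta'$, and the kernel of $T$ vanishes at $(\eta',\eta)$. This proves the claim.

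Since $\|T\|\le2Y/R$ and $\|\Lambda(1-P_0)\|\le Y^{-2}$, the claim together with \eqref{model} and \eqref{tail} gives
\[
\|\Lambda T\widetilde\psi\|\lesssim\frac YR\Bigl(Y^{-2}\|\Lambda^{-1}\widetilde\psi\|+\|(1-\widetilde P)\widetilde\psi\|\Bigr)\lesssim K/Y\le K^{-4}.
\]
Thus \eqref{compare} is $O(K^{-3}R)$, and \eqref{tail} finishes the proof.
\end{proof}

\section{The estimate for the derivative of the resolvent}

We now prove Theorem~\ref{deriv}. Conjugation by an exponential weight (the Combes--Thomas argument \cite{CT}) gives $\|e^{c\langle x\rangle/R}u_\pm\|_{H^2}\lesssim R$ with some $c>0$. So the replacement of $V$ by $V\one_{\{|x|\le XR\}}$ changes $m'(z)$ by $O(R^3e^{-cX})$. From now on we assume that $V=0$ for $|x|>XR$, and we consider only those $(A,E)$ for which \eqref{apriori} holds.

Let $\chi=1-\vartheta(2x/r)$ and $v_\pm=\chi u_\pm$. On the support of $\chi$ we have $f=0$ and $|V|\lesssim X^{25}/R$. The equation for $u_\pm$ and \eqref{apriori} give
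\begin{equation}\label{onshell}
\|\Lambda^{-2}v_\pm\|\lesssim X^{26}R^{1/2}.
\end{equation}
The next lemma shows that a single plane wave cannot turn the outgoing solution $v_+$ into the incoming solution $v_-$.

\begin{lemma}\label{bragg}
Let $K\ge X^{26}$, $|G|\ge1/K$, $\|g\|_\infty\le K$ and $\supp\widehat g\subset B(G,K/R)$. Outside a further subset of $\Omega$ of measure $O(K^{-2})$,
\[
|\langle gv_+,v_-\rangle|\lesssim K^{-2}R .
\]
\end{lemma}

\begin{proof}
Put $\ell=RK^{-10}$, $\Pi_\xi=\vartheta(\ell(D-\xi))$ and $U=V\one_{\{|x|\ge\ell\}}$. Then $\|U\|_\infty\lesssim K^{11}/R$ and $\|U\|\lesssim K$. Discard the set where $|E-p(G)/4|<K^{-2}$. Discard also the exceptional set of Theorem~\ref{local} for $U$ and $G$, taken with $K^{100}$ in place of $K$.

By \eqref{onshell}, restriction to the frequencies $|p-E|\le K^6/R$ changes $v_\pm$ by $O(K^{-5}R^{1/2})$. For the restricted functions, Lemma~\ref{geom}(i) shows that only pairs of frequencies within $O(K^8/R)$ of $(\xi_G^\pm,\xi_G^\pm+G)$ contribute to the inner product. Therefore
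\begin{equation}\label{twoterms}
\langle gv_+,v_-\rangle=\sum_{\xi=\xi_G^\pm}\langle g\,\Pi_\xi v_+,\Pi_{\xi+G}v_-\rangle+O(K^{-3}R),
\end{equation}
where the sum is empty if $E\notin J_G$. Fix one of the two terms and let $\nu=\pm n/|n|$, with $n$ and the sign as in \eqref{chord}. Then
\begin{equation}\label{drift}
A\nu\cdot\xi=A\nu\cdot(\xi+G)=t/|n|\gtrsim1/K .
\end{equation}
Consequently, the integral of $|p-z|^{-2}$ over any segment parallel to $\nu$ in $B(\xi,2/\ell)$ or $B(\xi+G,2/\ell)$ is $O(KR)$. Apply the Cauchy--Schwarz inequality along these segments and Plancherel's theorem in the other variable. By \eqref{onshell}, the functions $|\Pi_\xi v_+|^2$ and $|\Pi_{\xi+G}v_-|^2$ have integrals $O(K^3)$ over every line $x\cdot\nu=\mathrm{const}$. So the strip $|x\cdot\nu|\le K\ell$ contributes $O(K^5\ell)=O(K^{-5}R)$ to \eqref{twoterms}. The lemma will follow from
\begin{equation}\label{oneside}
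\|\Pi_\xi v_+\|_{L^2(x\cdot\nu<-K\ell)}+\|\Pi_{\xi+G}v_-\|_{L^2(x\cdot\nu>K\ell)}\lesssim K^{-4}R^{1/2}.
\end{equation}

We call a quantity negligible if it is $O(R^{-j})$ for every $j$. Let $F_0$ be a unit vector supported in $x\cdot\nu<-K\ell$, and let $F=\one_{B(\xi,3/\ell)}(D)\chi\Pi_\xi F_0$. Since $r/\ell\ge K$, the difference $F-\chi\Pi_\xi F_0$ is negligible in $L^2$. Hence $F$ is negligible in $L^2(x\cdot\nu>-4\ell)$, and $\langle\Pi_\xi v_+,F_0\rangle$ equals $\langle u_+,F\rangle$ up to a negligible error.

Put $\psi=(H_0+U-\bar z)^{-1}F$, so that $\|\psi\|_{H^1}\lesssim R$. Take a real $\phi_0\in C_c^\infty(-4,-3)$ with $\int\phi_0^2=1$, and let
\[
\phi(x)=\phi_0(x\cdot\nu/\ell),\qquad k(x)=\int_{-\infty}^{x\cdot\nu/\ell}\phi_0^2(s)\,ds .
\]
Multiply the equation for $\psi$ by $k\bar\psi$, integrate, and take the imaginary part. The potential drops out, and we obtain the flux identity
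\begin{equation}\label{flux}
\frac1R\int k|\psi|^2dx+\frac1\ell\bigl\langle(A\nu\cdot D)(\phi\psi),\phi\psi\bigr\rangle=\Im\int kF\bar\psi\,dx .
\end{equation}
The right-hand side is negligible. By Theorem~\ref{local} and \eqref{drift}, up to an error of norm $O(K^{-100}R)$, the frequencies $\eta$ of $\psi$ satisfy $A\nu\cdot\eta\gtrsim1/K$. The function $\phi$ varies on the scale $\ell\geq K^2$. So the part of $\phi\psi$ with frequencies in $A\nu\cdot\eta<0$ also has norm $O(K^{-100}R)$, and the inner product in \eqref{flux} is bounded below by $-O(K^{-100}R^2)$. Thus
\[
\|\psi\|_{L^2(x\cdot\nu>-3\ell)}\lesssim K^{-45}R .
\]
Let $h=h_0(x\cdot\nu/\ell)$, where $h_0$ is smooth, equals $1$ on $(-\infty,-2]$ and vanishes on $[-1,\infty)$. On the support of $h$ we have $V=U$ and $f=0$, so $(H_0+U-z)(hu_+)=[H_0,h]u_+$. Therefore
\[
|\langle hu_+,F\rangle|=|\langle[H_0,h]u_+,\psi\rangle|\lesssim\ell^{-1}\|u_+\|_{H^1}K^{-45}R\lesssim K^{-34}R^{1/2},
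\]
while $\langle(1-h)u_+,F\rangle$ is negligible. This bounds the first term in \eqref{oneside}.

For the second term, interchange $z$ and $\bar z$, replace $\xi$ by $\xi+G$, and replace $x\cdot\nu$ by $-x\cdot\nu$ in all cutoffs. Both terms on the left of \eqref{flux} change sign, and the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deriv}]
The functions $u_\pm$ decay exponentially in $H^2$. In dimension two, integration by parts gives the virial identity
\[
\langle x\cdot\nabla u_+,H_0u_-\rangle+\langle H_0u_+,x\cdot\nabla u_-\rangle=\int\dv\bigl(x\,(A\nabla u_+\cdot\nabla\bar u_-)\bigr)dx=0 .
\]
Substituting the equations for $u_\pm$, we obtain
\begin{equation}\label{virial}
2z\,m'(z)=-\int Vx\cdot\nabla(u_+\bar u_-)\,dx+\langle x\cdot\nabla u_+,f\rangle+\langle f,x\cdot\nabla u_-\rangle .
\end{equation}
By \eqref{apriori}, the last two terms are $O((XR)^{1/2})$, and the integral over $|x|<r$ is
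\[
O\bigl(X\,(X^{-5}R)^{1/2}(XR)^{1/2}\bigr)=O(R/X).
\]
The rest of the integral is $\int W\cdot\nabla(v_+\bar v_-)\,dx$, where $W=xV\one_{\{|x|\ge r\}}$. We have $\|W\|_\infty\lesssim X^2$ and $\|W\|\lesssim X^3R$. With a large constant $C_J$, split
\[
W=W_1+W_2+W_3,\qquad W_1=\vartheta(X^4D)W,\qquad W_3=(1-\vartheta(D/C_J))W .
\]
Since $\|\dv W_1\|_\infty\lesssim X^{-2}$, the contribution of $W_1$ is $O(R/X)$. The part $W_3$ does not connect two frequencies in $|p-E|\le1$. The remaining parts of $v_\pm$ have $H^1$ norm $O(X^{26}R^{-1/2})$ by \eqref{onshell}, so $W_3$ contributes $O(X^{29})$.

The contribution of $W_2$ is $-\langle gv_+,v_-\rangle$ with $g=\dv W_2$. Apply Theorem~\ref{decomp} to $g$ with $K=X^{53}$. Outside the exceptional set, \eqref{onshell} gives
\[
|\langle g^\flat v_+,v_-\rangle|\le\|\Lambda g^\flat\Lambda\|\,\|\Lambda^{-1}v_+\|\,\|\Lambda^{-1}v_-\|\lesssim R/X .
\]
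For some $K_1=X^C$ there are at most $K_1$ terms $g_G$, and each satisfies the assumptions of Lemma~\ref{bragg} with $K=K_1$. Outside a set of measure $O(1/K_1)$, their total contribution is $O(R/K_1)$. All the parameters used are absolute powers of $X=R^\eps$, and we fix $\eps$ so small that they are in the allowed ranges.

We have proved that $|m'(z)|\lesssim R/X$ outside a subset of $\Omega$ of measure $O(1/X)$. On this subset, \eqref{trivial} and the Cauchy--Schwarz inequality bound the integral of $|R^{-1}m'(z)|^{1/2}$ by $O(X^{-1/2})$. The integral over its complement is also $O(X^{-1/2})$.
\end{proof}

\section{Appendix}

The first lemma uses the notation \eqref{chord}.

\begin{lemma}\label{geom}
{\rm(i)} Let $|G|\ge1/K$, $|E-p(G)/4|\ge1/K$ and $0<\tau\le K^{-3}$. If $|p(\eta)-E|+|p(\eta+G)-E|\le\tau$, then $E\in J_G$ and $\eta$ is within $O(K\tau)$ of $\xi_G^+$ or $\xi_G^-$.

{\rm(ii)} Let $G\neq0$ and $d=|\zeta||\zeta-G|>0$. For every $\tau>0$,
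\[
\bigl|\{E\in J_G:|p(\xi_G^\pm+\zeta)-E|\le\tau d\}\bigr|\lesssim\tau,\qquad
\int_{J_G}\frac{dE}{|p(\xi_G^\pm+\zeta)-z|^2}\lesssim\frac Rd .
\]
\end{lemma}

\begin{proof}
(i) Write $\eta=-G/2+sG+yn$. Then $p(\eta)$ and $p(\eta+G)$ are $(s\mp1/2)^2p(G)+y^2$. Their difference gives $|sG|\lesssim K\tau$. Their mean then gives $|y^2-E+p(G)/4|\lesssim\tau$. Hence $E-p(G)/4\ge1/K$ and $\bigl||y|-t\bigr|\lesssim K^{1/2}\tau$.

(ii) We have $p(\xi_G^\pm+\zeta)-E=\alpha+\beta t$, where $\alpha=A\zeta\cdot(\zeta-G)$ and $\beta=\pm2An\cdot\zeta$ do not depend on $E$. Moreover,
\[
\alpha^2+p(G)\beta^2/4=p(\zeta)p(\zeta-G).
\]
If $J_G$ is not empty, then $p(G)\lesssim1$, so $|\alpha|+|\beta|\gtrsim d$. Since $t$ is bounded, either $|\beta|\gtrsim d$ or $|\alpha+\beta t|\gtrsim d$ on the whole range of $t$. As $dE=2t\,dt$, the first estimate follows. The second one follows from the first by integrating the distribution function.
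\end{proof}

The second lemma is the classical gain of half a derivative for the Radon transform.

\begin{lemma}\label{radon}
Let $\varphi\in L^2(\R^2)$ be supported in a fixed bounded set, and let
\[
\mathcal R\varphi(y)=\int\varphi(-y_1-\tau y_2,\tau)\,d\tau .
\]
Then $\mathcal R\varphi=\Gamma_1+\Gamma_2$, where $\|\Gamma_1\|_{H^{1/2}}+\|\Gamma_2\|_{W^{1,\infty}}\lesssim\|\varphi\|$.
\end{lemma}

\begin{proof}
If $\widetilde\varphi$ is the Fourier transform of $\varphi$ in the first variable, then
\[
\mathcal R\varphi(y)=\frac1{2\pi}\iint\widetilde\varphi(\sigma,\tau)e^{-i(\sigma y_1+\sigma\tau y_2)}\,d\sigma\,d\tau .
\]
Let $\Gamma_1$ and $\Gamma_2$ be the parts with $|\sigma|>1$ and $|\sigma|\le1$. The bound for $\Gamma_2$ is the Cauchy--Schwarz inequality. The map $(\sigma,\tau)\mapsto(\sigma,\sigma\tau)$ has Jacobian $|\sigma|$, and $\tau$ is bounded. By Plancherel's theorem,
\[
\|\Gamma_1\|_{H^{1/2}}^2\sim\iint_{|\sigma|>1}\frac{\langle(\sigma,\sigma\tau)\rangle}{|\sigma|}\,|\widetilde\varphi(\sigma,\tau)|^2d\sigma\,d\tau\lesssim\|\varphi\|^2 .\qedhere
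\]
\end{proof}

\end{document}
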